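\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\EX}{\mathrm{EX}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title{\bf\Large The density Hajnal--Szemer\'edi Theorem, and tilings by general graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For all $r\ge 3$, $k\ge 1$ and $n\ge rk$, we determine exactly the maximum number of edges in an $n$-vertex graph without $k$ vertex-disjoint copies of $K_r$. This solves a problem of Allen, B\"ottcher, Hladk\'y, and Piguet. The proof rests on a strengthening of the Hajnal--Szemer\'edi Theorem in terms of degree sums of cliques.

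For an arbitrary graph $F$, we show that the corresponding maximum is given asymptotically, over the whole range, by a finite optimization problem whose value is piecewise quadratic. As a consequence, for graphs we extend the main theorem of Hou, Li, Liu, Yuan, and Zhang to its asymptotically optimal range.

\medskip
\noindent\textbf{Keywords:} Tur\'an problems, the Corr\'adi--Hajnal Theorem, the Hajnal--Szemer\'edi Theorem, $F$-matching, fractional cover.
\end{abstract}

\section{Introduction}
\subsection{Motivation}
For a graph $G$, let $|G|$ be its number of edges and $\nu(F,G)$ the largest number of vertex-disjoint copies of $F$ in it. The \textbf{Tur\'an number} $\ex(n,kF)$ is the maximum of $|G|$ over $n$-vertex graphs with $\nu(F,G)<k$, and $\EX(n,kF)$ is the set of graphs attaining it. We write $G_1\bowtie G_2$ for the \textbf{join} of two graphs, and $T(n,\ell)$ for the balanced complete $\ell$-partite graph on $n$ vertices.

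The minimum degree that forces $k$ disjoint copies of $K_r$ was found by Corr\'adi and Hajnal~\cite{CH} for $r=3$ and by Hajnal and Szemer\'edi~\cite{HS} in general. Less is known about the number of edges that does so. Erd\H{o}s and Gallai~\cite{EG} settled the case $r=2$. Erd\H{o}s~\cite{Er}, Moon~\cite{Mo}, and Simonovits~\cite{Si} showed that $K_{k-1}\bowtie T(n-k+1,r-1)$ is extremal in various ranges where $k$ is small compared with $n$. Hou, Li, Liu, Yuan, and Zhang extended this to a wide class of hypergraphs. For graphs their theorem reads as follows, where $d(n,F):=2\,\ex(n,F)/n$.

\begin{theorem}[{Hou--Li--Liu--Yuan--Zhang~\cite[Theorem~1.7]{HLLYZ}}]\label{THM:source}
Let $F$ be a graph on $f$ vertices with $\chi(F)=\ell+1\ge3$. Suppose that for some $c>0$ and all large $n$,
\begin{enumerate}[label=(\alph*)]
\item every $F$-free $n$-vertex graph of average degree at least $d(n,F)-cn$ has maximum degree at most $d(n,F)+\frac{n}{4\ell f}$, and
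\item $|\ex(n,F)-\ex(n-1,F)-d(n-1,F)|\le \frac{n}{8\ell f}$.
\end{enumerate}
Then there is $c_F>0$ such that for all large $n$ and all $t\le c_Fn$,
\begin{align}\label{equ:join}
\EX(n,(t+1)F)=K_t\bowtie \EX(n-t,F).
\end{align}
\end{theorem}

The constant $c_F$ obtained there is at most $1/(128\ell f^2)$. The same authors asked for $\ex(n,(t+1)F)$ in the whole range of $t$. They also asked for the largest $s(n,F)$ such that the members of $K_t\bowtie\EX(n-t,F)$ are extremal for all $t\le s(n,F)$, and for $\liminf s(n,F)/n$; see~\cite[Problems~6.2--6.4]{HLLYZ}.

For cliques, the whole range has been treated only when $r$ or $k$ is small. Allen, B\"ottcher, Hladk\'y, and Piguet~\cite{ABHP15} determined $\ex(n,kK_3)$ for large $n$ and all $k$, and raised the problem for larger cliques. Hou, Hu, Liu, and Zhang~\cite{HHLZ} determined $\ex(n,kK_4)$ up to $O(n)$, conjectured its exact value for large $n$, and proposed $r+1$ candidate constructions for $r\ge5$. For all $n$ and $r$, the answer is known for $k=2$~\cite{CLY}, $k=3$~\cite{Zh,ZY} (see also~\cite{KPXZ}), and $k=4$~\cite{KPZ}. The case $n=rk$ is due to Akiyama and Frankl~\cite{AF}. For bipartite $F$, asymptotic results include~\cite{GH,CLSW}.

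\subsection{Main results}
Fix $r\ge3$. Given $k\ge 1$ and $n\ge rk$, put
\[
m:=n-rk+1\qquad\text{and}\qquad \tau(N,s):=\binom N2-|T(N,s)|.
\]
The following $n$-vertex graphs contain no $kK_r$. They are the natural extensions of constructions in~\cite{ABHP15,HHLZ}, and we claim no novelty for them.
\begin{itemize}
\item For $1\le s\le r-1$, take $K_{(r-s)k-1}\bowtie T(sk+m,s)$. Every $K_r$ uses at least $r-s$ vertices of the first factor. The number of non-edges is
\[a_s(k,m):=\tau(sk+m,s).\]
\item If $m>(r-2)k$, insert a $K_{2k-1}$ into one part of $T(n,r-1)$. Every $K_r$ uses at least two of its vertices. The number of non-edges is
\[b(k,m):=\tau(n,r-1)-\binom{2k-1}{2}.\]
\item If $rm<k$, take the disjoint union of $K_{n-(r-1)m}$ and an independent $m$-set $Z$, and join it to $T((r-2)m,r-2)$. No $K_r$ meets $Z$, and only $rk-1$ vertices lie outside $Z$. The number of non-edges is
\[c(k,m):=mn-(r-1)\binom{m+1}{2}.\]
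\end{itemize}
Let $g(k,m)$ be the minimum of $a_1(k,m),\dots,a_{r-1}(k,m)$, together with $b(k,m)$ if $m>(r-2)k$, and with $c(k,m)$ if $rm<k$.

\begin{theorem}\label{THM:clique}
For all integers $r\ge3$, $k\ge1$ and $n\ge rk$,
\[
\ex(n,kK_r)=\binom n2-g(k,n-rk+1).
\]
\end{theorem}

Our main tool is the following statement, whose case $n=rk$ is the Hajnal--Szemer\'edi Theorem.

\begin{theorem}\label{THM:degree-sum}
Let $r\ge2$, $k\ge1$, and let $G$ be a graph on $n\ge rk$ vertices. If every clique $J$ of $G$ with at most $r$ vertices satisfies
\[
\sum_{v\in J}\bigl(n-k-d_G(v)\bigr)\le n-rk,
\]
then $\nu(K_r,G)\ge k$.
\end{theorem}

\subsection{General graphs}
Let $F$ be a graph with $f\ge2$ vertices. Isolated vertices of $F$ do not affect $\ex(n,kF)$ when $kf\le n$, so we assume throughout that there are none.

A \textbf{pattern} is a finite graph $P$ in which loops are allowed. Its adjacency matrix $A_P$ has a diagonal entry $1$ at each loop. A \textbf{cover} of $P$ is a vector $w\in[0,1]^{V(P)}$ with $\sum_{u\in V(F)}w_{\varphi(u)}\ge1$ for every homomorphism $\varphi\colon F\to P$. A triple $(P,w,z)$ is \textbf{$x$-feasible} if $w$ is a cover of $P$, $z$ is a probability vector on $V(P)$, and $w\cdot z\le x$. Its \textbf{density} is $z^{\top}A_Pz$. For $x\ge0$ define
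\[
\lambda_F(x):=\max\left\{z^{\top}A_Pz\colon (P,w,z)\text{ is $x$-feasible and }|V(P)|\le 7f\right\}.
\]

\begin{theorem}\label{THM:general}
For every graph $F$ we have, uniformly in $0\le t\le n$,
\[
\ex(n,(t+1)F)=\lambda_F(t/n)\,\frac{n^2}{2}+o(n^2).
\]
The function $\lambda_F$ is continuous and consists of finitely many pieces, each a polynomial of degree at most two with rational coefficients.
\end{theorem}

Now suppose that $\chi(F)=\ell+1\ge3$, and let
\[
x_F:=\max\left\{x\in[0,1/f]\colon \lambda_F(y)=1-\frac{(1-y)^2}{\ell}\text{ for all }y\in[0,x]\right\}.
\]
A single looped vertex shows that $\lambda_F(1/f)=1$, so $x_F<1/f$. The next result says that $x_F$ is the optimal constant in Theorem~\ref{THM:source}.

\begin{theorem}\label{THM:range}
Let $F$ be a graph with $\chi(F)\ge3$.
\begin{enumerate}[label=(\roman*)]
\item We have $x_F>0$ if and only if $\chi(F-v)<\chi(F)$ for some vertex $v$.
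\item For every $\varepsilon>0$ and all large $n$, \eqref{equ:join} holds whenever $0\le t\le(x_F-\varepsilon)n$.
\item We have $\lim_{n\to\infty}s(n,F)/n=x_F$.
\end{enumerate}
\end{theorem}

Section~\ref{SEC:app} lists some consequences. Theorems~\ref{THM:clique} and~\ref{THM:degree-sum} are proved in Section~\ref{SEC:clique}, which relies on no outside result except Tur\'an's Theorem. Theorems~\ref{THM:general} and~\ref{THM:range} are proved in Section~\ref{SEC:general}.

\section{Applications}\label{SEC:app}
\subsection{Complete graphs}
For $r=3$, Theorem~\ref{THM:clique} removes the assumption that $n$ is large from the formula of~\cite{ABHP15}. For $r=4$, the quantities $a_3,b,a_2,a_1,c$ count the non-edges of the graphs $E_1,\dots,E_5$ of~\cite{HHLZ}, so the exact value conjectured there is correct. For every $r$ we can locate the first change of extremal construction.

\begin{corollary}
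For fixed $r\ge3$ we have $s(n,K_r)=\frac{2n}{4r-3}+O(1)$.
\end{corollary}
\begin{proof}
If $k=t+1\le\frac{2n}{4r-4}$, then $m>(r-2)k$, so $g=\min\{a_{r-1},b\}$ by Lemma~\ref{LEM:mono}(c) below. Since $\tau(N,s)=\frac{N^2}{2s}-\frac N2+O(1)$,
\[
b-a_{r-1}=\frac{t\,\bigl(2n-(4r-3)t-3(r-1)\bigr)}{2(r-1)}+O(1),
\]
and the assertion follows.
\end{proof}

\subsection{Edge-critical graphs}
Suppose that $\chi(F)=\ell+1\ge3$ and that deleting some edge lowers $\chi(F)$. Then $\EX(n,F)=\{T(n,\ell)\}$ for large $n$~\cite{Si}. By Theorem~\ref{THM:range}, $x_F>0$, and for large $n$ the graph $K_t\bowtie T(n-t,\ell)$ is the only member of $\EX(n,(t+1)F)$ for all $t\le(x_F-\varepsilon)n$. No larger constant can replace $x_F$. This is the sharp form of~\cite[Theorem~2.1]{HLLYZ}.

\section{Proofs of Theorems~\ref{THM:clique} and~\ref{THM:degree-sum}}\label{SEC:clique}
We work in the complement $H$ of $G$. A \textbf{$k$-packing} is a family of $k$ disjoint independent $r$-sets. For $S\subset V(H)$, let $d_S(v)$ be the number of neighbors of $v$ in $S$, and let $d(S):=\sum_{v\in S}d_H(v)$. A set is \textbf{dominating} if every vertex outside it has a neighbor in it. Every maximal independent set is dominating.

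\subsection{Preparations}
The first lemma is a form of a theorem of Allen, B\"ottcher, Hladk\'y, and Piguet~\cite{ABHP14}. We include a proof for completeness.

\begin{lemma}\label{LEM:useless}
If an $n$-vertex graph $H$ has a set $Z$ of $m$ vertices, none of which lies in an independent $r$-set, then $|H|\ge mn-(r-1)\binom{m+1}{2}$.
\end{lemma}
\begin{proof}
Partition $V(H)$ into $I_1,I_2,\dots$ by repeatedly removing a maximum independent set, and let $p_i=|I_i|$. Each vertex of $I_i$ has a neighbor in each earlier set. If $p_i\ge r$, then $Z$ avoids $I_1\cup\dots\cup I_i$, and each vertex of $Z$ has at least $p_i-r+2$ neighbors in $I_i$. Writing $y_+=\max\{y,0\}$, we get
\[
|H|\ge\sum_i\bigl((i-1)p_i+m(p_i-r+1)_+\bigr)\ge\sum_i\bigl(mp_i-(r-1)(m-i+1)_+\bigr).
\]
The second inequality holds term by term: it is clear for $i>m$, and for $i\le m$ it says $m(p_i-r+1)_+\ge(m-i+1)(p_i-r+1)$. The lemma follows.
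\end{proof}

\begin{lemma}\label{LEM:dominate}
Let $r\ge1$. Suppose that $H$ has an independent $r$-set and a maximal independent set of size less than $r$. Then there are an independent $r$-set $K$ and a vertex $v$ with a neighbor in $K$ such that $K\cup\{v\}$ is dominating.
\end{lemma}
\begin{proof}
We use induction on $r$, the case $r=1$ being vacuous. Call a maximal independent set small if its size is less than $r$, and large otherwise. If some vertex $u$ lies in both a small and a large one, apply the induction hypothesis to $H-u-N(u)$ with $r-1$, and add $u$ to the resulting independent set.

Otherwise $V(H)$ splits into nonempty sets $A$ and $B$, whose vertices lie only in small and only in large maximal independent sets, respectively. Two nonadjacent vertices lie in a common maximal independent set, so $A$ is completely joined to $B$. Take any independent $r$-set $K\subset B$ and any $v\in A$.
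\end{proof}

We turn to the function $g$. Here $r\ge 3$. We regard $a_s$, $b$, $c$ as given by their formulas for all $k\ge1$ and $m\ge0$, with $n=rk+m-1$, and keep the definition of $g$. In particular $g(k,0)=c(k,0)=0$. Removing a vertex from a largest part, or from every part, of a Tur\'an graph gives
\begin{align}
a_s(k,m)-a_s(k,m-1)&=k-1+\lceil m/s\rceil,\label{equ:dm}\\
a_s(k,m)-a_s(k-1,m)&=s(k-1)+m.\label{equ:dk}
\end{align}

\begin{lemma}\label{LEM:mono}
The following hold, with all functions evaluated at $(k,m)$.
\begin{enumerate}[label=(\alph*)]
\item If $m\ge(s+1)(k-1)$, then $a_{s+1}\le a_s$.
\item If $m\le sk$, then $a_s\le a_{s+1}$.
\item If $m\ge(r-2)(k-1)$ and $rm\ge k$, then $g=\min\{a_{r-1},b\}$.
\item If $m\ge(r-1)(k-1)$, then $a_{r-1}\le b$.
\end{enumerate}
\end{lemma}
\begin{proof}
Sum the polynomial identity $\binom y2-(2k-1)(y-k)=\binom{y-2k+1}{2}=\binom{2k-y}{2}$ over the part sizes $y$ of $T(sk+m,s)$. This gives
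\[
a_s-(2k-1)m=\begin{cases}\tau(m-s(k-1),s)&\text{if }m\ge s(k-1),\\ \tau(sk-m,s)&\text{if }m\le sk.\end{cases}
\]
As $\tau$ is nondecreasing in its first argument and nonincreasing in its second, (a) follows. For (b), the parts of $T((s+1)k-m,s+1)$ have size at most $k$, so deleting one leaves $s$ parts with at least $sk-m$ vertices in total.

For (c), part (a) gives $a_s\ge a_{r-2}$ for $s\le r-2$. Adding a part of size $2k-1$ to $T((r-2)k+m,r-2)$ gives a complete $(r-1)$-partite graph on $n$ vertices, so $a_{r-2}\ge b$. If $m\le(r-2)k$, then all its parts have size $2k-1$ or $2k$, so $a_{r-2}=b$. This proves (c).

For (d), all parts of $T(n-k+1,r-1)$ have size at least $2k-1$. Hence $\tau(n,r-1)\ge a_{r-1}+(k-1)(2k-1)=a_{r-1}+\binom{2k-1}{2}$.
\end{proof}

For $k\ge2$ and $m\ge1$ define
\[
\delta:=g(k,m)-g(k,m-1),\quad \kappa:=g(k,m)-g(k-1,m),\quad \gamma:=g(k,m)-g(k-1,m-1).
\]
To bound such a difference, we take a formula attaining the subtracted term and use the same formula as an upper bound for $g(k,m)$.

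\begin{lemma}\label{LEM:increments}
Let $k\ge2$, $m\ge1$ and $n=rk+m-1$.
\begin{enumerate}[label=(\roman*)]
\item If $r(m-1)<k$, then $g(k,m)\le c(k,m)$ and $\kappa\le k-1+m$.
\item If $r(m-1)\ge k$, then $\gamma\le n-r$ or $(r-1)\delta<n$. Moreover, for every integer $j\ge1$,
\begin{align}\label{equ:dichotomy}
\delta\le k-1+\lceil m/j\rceil\qquad\text{or}\qquad\kappa\le j(k-1)+m.
\end{align}
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Here $m\le k-1$. If $rm<k$, then $g(k,m)\le c(k,m)$ by definition. If $rm\ge k$, the same inequality follows from
\[
c(k,m)-a_1(k,m)=m\left((r-1)k-1-\frac{(r-2)(m+1)}{2}\right)-\binom k2\ge\frac{m(rk-2)}{2}-\binom k2\ge0.
\]
By Lemma~\ref{LEM:mono}(b), either $g(k-1,m)=a_1(k-1,m)$, or $rm<k-1$ and $g(k-1,m)=c(k-1,m)$. In the first case $\kappa\le k-1+m$ by~\eqref{equ:dk}. In the second, $\kappa\le rm<k-1$.

(ii) The formula $c$ does not enter any of the four values of $g$ involved.

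\textbf{Case 1:} $m\le(r-2)(k-1)$. Then $b$ does not enter them either. If $m\le j(k-1)$, then by Lemma~\ref{LEM:mono}(b) the value $g(k-1,m)$ is attained by some $a_s$ with $s\le j$. Otherwise $m-1\ge j(k-1)$, so $j\le r-3$, and by Lemma~\ref{LEM:mono}(a) the value $g(k,m-1)$ is attained by some $a_s$ with $s\ge j$. So~\eqref{equ:dichotomy} follows from~\eqref{equ:dk} or~\eqref{equ:dm}.

By Lemma~\ref{LEM:mono}(b), $g(k-1,m-1)$ is attained by some $a_s$ with $s\le r-2$. Take the largest such $s$. We claim that $m\le(r-s-1)s(k-1)$. For $s=r-2$ this is the case assumption. For $s\le r-3$, Lemma~\ref{LEM:mono}(a) and the choice of $s$ give $m\le(s+1)(k-2)\le 2s(k-1)$. Therefore
\[
\gamma\le s(k-1)+m+k-2+\lceil m/s\rceil\le r(k-1)+m-1=n-r.
\]

\textbf{Case 2:} $m>(r-2)(k-1)$. Lemma~\ref{LEM:mono}(c) applies at $(k,m)$ and at $(k,m-1)$, so $\delta\le\lceil n/(r-1)\rceil-1$. In particular $(r-1)\delta<n$. Since $n=((r-2)k+m)+(2k-1)$ and $2k-1\le k+\frac{m}{r-2}$, we have $\frac{n}{r-1}\le k+\frac m{r-2}$. This gives~\eqref{equ:dichotomy} for $j\le r-2$.

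It remains to show that $\kappa\le(r-1)(k-1)+m$. This follows from~\eqref{equ:dk} if $g(k-1,m)$ is attained by some $a_s$. Otherwise $g(k-1,m)=b(k-1,m)<a_{r-1}(k-1,m)$. Then $m<(r-1)(k-2)$ by Lemma~\ref{LEM:mono}(d), so $n\le(r-1)(3k-2)$. Hence
\begin{align*}
\kappa\le b(k,m)-b(k-1,m)&=\left(\left\lceil\frac n{r-1}\right\rceil-1\right)+(n-r)-(4k-5)\\
&\le n-r-k+2=(r-1)(k-1)+m.\qedhere
\end{align*}
\end{proof}

\subsection{Proof of Theorem~\ref{THM:degree-sum}}
In the complement, Theorem~\ref{THM:degree-sum} takes the following form.

\begin{theorem}\label{THM:complement}
Let $r\ge2$ and $k,m\ge1$. If a graph $H$ on $n=rk+m-1$ vertices has no $k$-packing, then it has an independent set $J$ with $1\le|J|\le r$ and $d(J)\ge|J|(k-1)+m$.
\end{theorem}

The accessible classes and solo neighbors below, and the count in Case~1, come from the proof of the Hajnal--Szemer\'edi Theorem by Kierstead and Kostochka~\cite{KK}. These tools were applied to $\ex(n,4K_r)$ in~\cite{KPZ}. We have no bound on the maximum degree. Its role is taken over by the choice of $W$ and by the count in Case~2.

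\begin{proof}
Suppose that adding an isolated vertex to $H$ creates no $k$-packing. A set $J$ that works for the larger graph also works for $H$ once the new vertex is removed from it, since that vertex contributes $1-k\le0$ to $\sum_{v\in J}(d(v)-k+1)$. So we may assume that adding an isolated vertex creates a $k$-packing.

A \textbf{coloring} of a set of $rk-1$ vertices is a partition into $k$ independent classes, one of size $r-1$ and the others of size $r$. By our assumption some set has a coloring. Among all such sets choose $W$ spanning the fewest edges, and let $L=V(H)\setminus W$. Then $|L|=m$, and $L$ contains no independent $r$-set. If every vertex of $L$ has at least $k$ neighbors in $W$, then a maximal independent subset $J$ of $L$ has $d(J)\ge k|J|+(m-|J|)$, and we are done.

So let $y_0\in L$ satisfy $d_W(y_0)\le k-1$, and put $U=W\cup\{y_0\}$. By the choice of $W$,
\begin{align}\label{equ:lowdeg}
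d_U(y)\le d_U(y_0)\le k-1\quad\text{for every $y\in U$ such that $U-y$ has a coloring.}
\end{align}
Given such a vertex $y$ and a coloring of $U-y$, let $V_0$ be the class of size $r-1$. For distinct classes, draw an arc $X\to Y$ if some vertex of $X$, called a \textbf{witness}, has no neighbor in $Y$. Also draw an arc $\{y\}\to Y$ if $y$ has no neighbor in $Y$. To \textbf{shift} along a directed path is to move a witness of each arc to the next class. This keeps the classes independent, and changes the sizes of the first and last sets only. A class is \textbf{accessible} if it has a path to $V_0$; in particular $V_0$ is accessible.

Choose $y\in U$ and the coloring so that the family $\cA$ of accessible classes is as large as possible. Let $p=|\cA|$ and $A=\bigcup\cA$, so $|A|=rp-1$. Then
\begin{align}\label{equ:outside}
\text{every vertex of $V(H)\setminus A$ has a neighbor in every class of $\cA$.}
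\end{align}
For a colored vertex this holds by definition. If an uncolored vertex had no neighbor in $X\in\cA$, we could shift from $X$ to $V_0$ and add that vertex to $X$, obtaining a $k$-packing. If $p=1$, then~\eqref{equ:outside} gives $d(V_0)\ge n-r+1=r(k-1)+m$, and $J=V_0$ works. So assume $p\ge2$.

Let $\cB$ be the family of classes reachable from $\{y\}$, let $q=|\cB|$, and let $B=\{y\}\cup\bigcup\cB$. Then $|B|=rq+1$. Also $q\ge1$ by~\eqref{equ:lowdeg}, and $\cA\cap\cB=\emptyset$ by~\eqref{equ:outside}. For each $x\in B$, the set $B-x$ splits into $q$ independent $r$-sets. This is clear for $x=y$, and otherwise we shift from $\{y\}$ to the class of $x$ and remove $x$. So $U-x$ has a coloring, and $d_U(x)\le k-1$. As $x$ has a neighbor in each of the $k-q$ classes outside $\cB$,
\begin{align}\label{equ:Bdeg}
d_B(x)\le q-1\quad\text{for all }x\in B.
\end{align}

For $X\in\cA$, let $\cD(X)$ consist of the classes in $\cA\setminus\{X\}$ all of whose paths to $V_0$ contain $X$. Note that $V_0\notin\cD(X)$ and that $\cD(V_0)\ne\emptyset$. Choose $X^*$ such that $\cD:=\cD(X^*)$ is nonempty and as small as possible, and put $h=|\cD|$. Every $I\in\cD$ has the following properties.
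\begin{enumerate}[label=(D\arabic*)]
\item Every class of $\cA\setminus\{I\}$ has a path to $V_0$ avoiding $I$. Indeed, a path to $V_0$ from a class of $\cD(I)$ visits $I$ and later $X^*$. So $\cD(I)\subset\cD\setminus\{I\}$, and $\cD(I)=\emptyset$ by minimality.
\item Every vertex of $I$ has a neighbor in each of the $p-1-h$ classes of $\cA\setminus(\cD\cup\{X^*\})$. Otherwise $I$ would have a path to $V_0$ avoiding $X^*$.
\end{enumerate}
For $z\in I\in\cD$, call $x\in B$ a \textbf{solo neighbor} of $z$ if $z$ is the only neighbor of $x$ in $I$.

\begin{claim}\label{CLAIM:solo}
If $z\in I\in\cD$ has a solo neighbor, then $z$ has a neighbor in every class of $\cA\setminus\{I\}$. The solo neighbors of $z$ form a clique, and there are at most $q$ of them.
\end{claim}
\begin{proof}
Let $x$ be a solo neighbor of $z$. Replace $I$ by $I^*=I-z+x$, and replace $\cB$ by a partition of $B-x$ into independent $r$-sets. This is a coloring of $U-z$. By (D1), all classes of $\cA\setminus\{I\}$ are still accessible. If $z$ had no neighbor in one of them, we would get a $k$-packing as in the proof of~\eqref{equ:outside}. This proves the first assertion.

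It follows that $z$ is not a witness for the first arc of a path from $I$ to $V_0$, so $I^*$ is accessible as well. If another solo neighbor $x'$ of $z$ were not adjacent to $x$, then the new class of $x'$ would send an arc to $I^*$. There would be more than $p$ accessible classes, contrary to our choice. So the solo neighbors form a clique, whose size is at most $q$ by~\eqref{equ:Bdeg}.
\end{proof}

\textbf{Case 1:} $h\ge q$. For $x\in B$, let $\sigma(x)$ be the number of classes of $\cD$ in which $x$ has exactly one neighbor. Then
\[
k-1\ge d_U(x)\ge d_B(x)+(k-q)+(h-\sigma(x)),
\]
so $\sigma(x)\ge h-q+d_B(x)+1$. Extend a class of $\cB$ to a maximal independent subset $M$ of $B$. Since $|M|\ge r$ and $M$ dominates $B$,
\[
\sum_{x\in M}\sigma(x)\ge(h-q)r+|B|=hr+1.
\]
The classes of $\cD$ contain only $hr$ vertices, so one of these vertices has two solo neighbors in $M$. This contradicts Claim~\ref{CLAIM:solo}.

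\textbf{Case 2:} $h<q$. Fix $I\in\cD$, and suppose that exactly $u$ of its vertices have a solo neighbor. By~\eqref{equ:outside} and Claim~\ref{CLAIM:solo}, every vertex outside $A$ has a neighbor in $I$, and at least $|B|-uq$ of them have two. By Claim~\ref{CLAIM:solo} and (D2), at least $u(p-1)+(r-u)(p-1-h)$ edges join $I$ to $A\setminus I$. Thus
\begin{align*}
d(I)&\ge(n-rp+1)+(rq+1-uq)+r(p-1)-(r-u)h\\
&=n-r+2+(r-u)(q-h)>r(k-1)+m,
\end{align*}
and $J=I$ works.
\end{proof}

\subsection{Proof of Theorem~\ref{THM:clique}}
\begin{proof}[Proof of Theorem~\ref{THM:clique}]
The constructions give the lower bound on $\ex(n,kK_r)$. For the upper bound we show, by induction on $n=rk+m-1$ with $k\ge1$ and $m\ge0$, that every $n$-vertex graph $H$ without a $k$-packing has $|H|\ge g(k,m)$.

Suppose that $|H|<g(k,m)$. Then $m\ge1$. Since $g(k,m)\le a_{r-1}(k,m)\le\tau(n,r-1)$, Tur\'an's Theorem gives an independent $r$-set, so $k\ge2$. For every vertex $v$ the graph $H-v$ has no $k$-packing, and for every independent $r$-set $K$ the graph $H-K$ has no $(k-1)$-packing. The induction hypothesis gives
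\begin{align}\label{equ:local}
d_H(v)<\delta\qquad\text{and}\qquad d(K)<\kappa.
\end{align}

\textbf{Case 1:} $r(m-1)\ge k$. We first show that every maximal independent set has at least $r$ vertices. Suppose not. Since such a set is dominating, \eqref{equ:local} gives $n\le(r-1)\delta$. So $\gamma\le n-r$ by Lemma~\ref{LEM:increments}(ii). Take $K$ and $v$ from Lemma~\ref{LEM:dominate}. At least $(n-r-1)+1\ge\gamma$ edges meet $K\cup\{v\}$. Thus $H-K-v$ has fewer than $g(k-1,m-1)$ edges and no $(k-1)$-packing, contrary to the induction hypothesis.

Now take $J$ from Theorem~\ref{THM:complement}, and let $j=|J|$. Some vertex of $J$ has degree at least $k-1+\lceil m/j\rceil$. Also $J$ extends to an independent $r$-set $K$, and $d(K)\ge j(k-1)+m$. By~\eqref{equ:local}, both alternatives in~\eqref{equ:dichotomy} fail, a contradiction.

\textbf{Case 2:} $r(m-1)<k$. By Lemma~\ref{LEM:increments}(i), $|H|<c(k,m)$ and $\kappa\le k-1+m$. Let $Z$ be the set of vertices lying in no independent $r$-set. Lemma~\ref{LEM:useless} gives $|Z|<m$, so $H':=H-Z$ has at least $rk$ vertices. By~\eqref{equ:local}, each of them has degree at most $k+m-2$. As $(r-1)(k+m-1)<rk$, every maximal independent set of $H'$ has at least $r$ vertices.

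Apply Theorem~\ref{THM:complement} to $H'$, with $m-|Z|$ in place of $m$, and extend the resulting set to an independent $r$-set $K$. Its degree sum in $H'$ is at least $k-1+m-|Z|$. Every vertex of $Z$ has a neighbor in $K$. So in $H$ we have $d(K)\ge k-1+m\ge\kappa$, contradicting~\eqref{equ:local}.
\end{proof}

\section{Proofs of Theorems~\ref{THM:general} and~\ref{THM:range}}\label{SEC:general}
\subsection{Preliminaries}
We pass from tilings to fractional covers, as Hladk\'y, Hu, and Piguet~\cite{HHP} did for the minimum degree problem. We use the Regularity Lemma and the Embedding Lemma in their standard forms; see~\cite{KS}.

\begin{lemma}\label{LEM:cover}
For every $\eta\in(0,1)$ and large $n$, every $n$-vertex graph $G$ has a spanning subgraph $G'$ with $|G'|\ge|G|-\eta n^2$ that has a cover of total weight at most $\nu(F,G)+\eta n$.
\end{lemma}
\begin{proof}
Take an $\varepsilon$-regular partition, with $\varepsilon\ll\eta,1/f$, into an exceptional set and $M\ge1/\varepsilon$ clusters of size $N$. Let $G'$ consist of the edges in regular pairs of density at least $\eta/2$, and let $R$ be the corresponding reduced graph. Then $|G'|\ge|G|-\eta n^2$.

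Let $w$ be a cover of $R$ of minimum total weight $\omega\le M$. By linear programming duality, there are $y_\varphi\ge0$, indexed by the homomorphisms $\varphi\colon F\to R$, with $\sum_\varphi y_\varphi=\omega$ and $\sum_\varphi y_\varphi|\varphi^{-1}(i)|\le1$ for each cluster $i$. For each $\varphi$ in turn, embed $\lfloor(1-\eta/2)y_\varphi N\rfloor$ further disjoint copies of $F$ according to $\varphi$. The Embedding Lemma allows this, since every cluster keeps at least $\eta N/2$ unused vertices. Hence $\nu(F,G)\ge(1-\eta/2)\omega N-M^f\ge\omega N-\eta n$.

Give each vertex the weight of its cluster, and exceptional vertices weight $0$. As $F$ has no isolated vertices, this is a cover of $G'$, and its total weight is $\omega N$.
\end{proof}

The next lemma bounds the size of the pattern. Passing to a maximizer of minimal support is an idea going back to~\cite{MS,BES}. In our setting it leaves room for only one nonpositive eigenvalue.

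\begin{lemma}\label{LEM:small}
For every $x$-feasible triple there is an $x$-feasible triple $(P,w,z)$ of at least the same density such that
\begin{enumerate}[label=(\alph*)]
\item $w$ is a vertex of the polytope of covers of $P$, and $z$ has positive entries and maximizes the density for these $P$, $w$ and $x$;
\item $A_P$ is negative definite on $S:=\{y\colon \one\cdot y=w\cdot y=0\}$;
\item $|V(P)|\le7f$.
\end{enumerate}
\end{lemma}
\begin{proof}
Among the $x$-feasible triples of at least the given density, choose one with the fewest vertices. Replace $w$ by a vertex of the polytope that minimizes $w\cdot z$, and then replace $z$ by a maximizer. Any vertex with $z_i=0$ could be deleted, so (a) holds.

Let $A=A_P$ and $0\ne y\in S$. The vector $z+\theta y$ is feasible for small $|\theta|$, so $z^\top Ay=0$ and $y^\top Ay\le0$. If $y^\top Ay=0$, we could increase $\theta$ until an entry vanishes, without changing the density. So (b) holds.

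If the density is $1$, then $P$ is complete with all loops. Its lightest vertex alone then suffices, and (c) holds. Otherwise let $B=\one\one^\top-A$. This matrix is positive definite on $S$, and it satisfies $z^\top Bz>0$ and $z^\top By=0$ for $y\in S$. So $B$ is positive definite on $S+\mathbb{R}z$, a subspace of codimension at most one.

Let $Q$ be the simple graph formed by the nonadjacent pairs of distinct vertices of $P$. The matrix $I+A_Q-B$ is diagonal and nonnegative, so $I+A_Q$ has at most one nonpositive eigenvalue. By interlacing, no induced subgraph of $Q$ has two eigenvalues that are at most $-1$, counted with multiplicity. Hence $Q$ has no induced $K_3$, $C_5$ or $2K_2$. Longer odd cycles contain an induced $2K_2$, so $Q$ is bipartite. As there is no induced $2K_2$, the neighborhoods on each side form a chain under inclusion.

Suppose that one side has four distinct nonempty neighborhoods. Then $Q$ has an induced subgraph whose biadjacency matrix is the $4\times4$ lower triangular matrix $C$ of ones. Since $C^\top C$ fixes the vector $(1,0,-1,-1)^\top$, one singular value of $C$ equals $1$, and the largest exceeds $1$. This gives two eigenvalues that are at most $-1$, a contradiction. So the vertices of $Q$ fall into at most $3+3+1=7$ groups according to their neighborhoods.

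The vertices of a group are pairwise adjacent in $P$ and have the same neighbors outside the group. Suppose that a group has more than $f$ vertices $u_1,u_2,\dots$, listed by nondecreasing weight $w$. Merge $u_f,u_{f+1},\dots$ into one looped vertex of weight $w_{u_f}$, adding up their entries of $z$. The density does not decrease, and $w\cdot z$ does not increase. Given a homomorphism from $F$ to the new pattern, we can redirect the preimages of the merged vertex injectively to those of $u_1,\dots,u_f$ that are not otherwise used. This gives a homomorphism to $P$ of no larger weight, so the new weights form a cover. This contradicts minimality, and (c) follows.
\end{proof}

We also use the Erd\H{o}s--Simonovits Stability Theorem~\cite{Si}. It states that if $\chi(F)=\ell+1\ge3$, then $\ex(n,F)=|T(n,\ell)|+o(n^2)$, and every $F$-free $n$-vertex graph with at least $|T(n,\ell)|-o(n^2)$ edges differs from a copy of $T(n,\ell)$ in $o(n^2)$ pairs.

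\subsection{Proofs of Theorems~\ref{THM:general} and~\ref{THM:range}}
\begin{proof}[Proof of Theorem~\ref{THM:general}]
By Lemma~\ref{LEM:small}, every $x$-feasible triple, of any size, has density at most $\lambda_F(x)$. The function $\lambda_F$ is nondecreasing, and it is right-continuous by compactness. For $0\le\theta\le1$, scale $z$ by $\theta$ and put the remaining mass on a new isolated vertex of weight $0$. This shows that $\lambda_F(\theta x)\ge\theta^2\lambda_F(x)$. So $\lambda_F$ is continuous, and uniformly so since it equals $1$ for $x\ge1/f$.

For the lower bound, take a triple attaining $\lambda_F(t/n)$. Blow up each vertex $i$ to $\lfloor z_in\rfloor$ vertices, forming a clique if $i$ has a loop, and add isolated vertices to reach $n$ vertices. Every copy of $F$ has weight at least $1$, and the total weight is at most $t$. So this graph has no $(t+1)F$. It has $\lambda_F(t/n)n^2/2-O(n)$ edges.

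For the upper bound, let $\nu(F,G)\le t$. The graph $G'$ of Lemma~\ref{LEM:cover}, its cover, and the uniform vector form a $(t/n+\eta)$-feasible triple. Hence $|G|\le\lambda_F(t/n+\eta)n^2/2+\eta n^2$, and uniform continuity gives the formula.

Finally, let $(P,w,z)$ attain $\lambda_F(x)$ and be as in Lemma~\ref{LEM:small}. There are finitely many possible pairs $(P,w)$, and $w$ is rational. Suppose that $w$ is not constant and $w\cdot z=x$. By (a) and (b), $z$ is the unique stationary point of the density on the affine space $\{\one\cdot z=1,\ w\cdot z=x\}$. This point is an affine function of $x$ with rational coefficients. In the remaining case $z$ is stationary on $\{\one\cdot z=1\}$, so $A_Pz=\mu\one$, where $\mu$ is the density. By the symmetry of $A_P$, the rational linear system $A_Pz=\mu\one$, $\one\cdot z=1$ determines $\mu$. Thus, at every $x$, the function $\lambda_F$ agrees with one of finitely many rational polynomials of degree at most two. By continuity, it can switch between them only at their finitely many intersection points.
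\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM:range}]
Let $\chi(F)=\ell+1$.

(i) If $\chi(F-v)=\ell+1$ for all $v$, then $K_{2t}\bowtie T(n-2t,\ell)$ has no $(t+1)F$, and so $x_F=0$.

Suppose now that $\chi(F-v)=\ell$ for some $v$. We verify the hypotheses of Theorem~\ref{THM:source}, which together with Theorem~\ref{THM:general} gives $x_F>0$. For (a), if $c$ is small, then by stability the graph differs from $T(n,\ell)$ in an arbitrarily small proportion of pairs. A vertex violating (a) has at least $n/(5\ell f)$ neighbors in each part. Choosing $f$ of them at random in each part gives, with positive probability, a complete $\ell$-partite graph in its neighborhood. This yields a copy of $F$, a contradiction.

For (b), deleting a vertex of minimum degree shows that $\ex(n,F)-\ex(n-1,F)\le d(n,F)=(1-1/\ell+o(1))n$. Conversely, by stability, a member of $\EX(n-1,F)$ has $f$ vertices with at least $(1-1/\ell-o(1))n$ common neighbors. Join a new vertex to these common neighbors. A copy of $F$ through the new vertex would miss one of the $f$ vertices, which could replace it. So the new graph is $F$-free, and (b) follows.

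(ii) We may assume that $x_F>0$, so that $\chi(F-v)=\ell$ for some $v$ and Theorem~\ref{THM:source} applies. All members of $K_t\bowtie\EX(n-t,F)$ have the same size and contain no $(t+1)F$. So if (ii) fails, there is a sequence of graphs $G\in\EX(n,(t+1)F)$ outside this family, with $n\to\infty$ and $t/n\to x\in(0,x_F)$. Put $\alpha=(1-x)/\ell$. The number of non-edges of $G$ is at most
\begin{align}\label{equ:nonedges}
\binom{n-t}{2}-\ex(n-t,F)=\left(\frac{(1-x)^2}{2\ell}+o(1)\right)n^2.
\end{align}

\begin{claim}\label{CLAIM:degree}
All but $o(n)$ vertices of $G$ have at most $(\alpha+o(1))n$ non-neighbors.
\end{claim}
\begin{proof}
Otherwise there is $\eta>0$ such that, along a subsequence, at least $\eta n$ vertices have at least $(\alpha+\eta)n$ non-neighbors. Fix $0<\theta\le\eta$ with $x<(1-\theta)x_F$, and delete $\lfloor\theta n\rfloor$ of them. This removes at least $(\theta\alpha+\theta\eta/2-o(1))n^2$ non-edges. By Theorem~\ref{THM:general} and the definition of $x_F$, the number of remaining non-edges is at least
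\[
\left(\frac{(1-\theta-x)^2}{2\ell}-o(1)\right)n^2\ge\left(\frac{(1-x)^2}{2\ell}-\theta\alpha-o(1)\right)n^2.
\]
This contradicts~\eqref{equ:nonedges}.
\end{proof}

The greedy choice in the next claim follows the approach of~\cite{HHP}.

\begin{claim}\label{CLAIM:X}
There is a set $X$ of $(x+o(1))n$ vertices such that $G-X$ can be made $F$-free by deleting $o(n^2)$ edges.
\end{claim}
\begin{proof}
By Lemma~\ref{LEM:cover}, deleting $o(n^2)$ edges gives a graph $G'$ with a cover $w$ of total weight at most $(x+o(1))n$. By Claim~\ref{CLAIM:degree}, there is a set $V_1$ of $n-o(n)$ vertices, each with at most $(\alpha+o(1))n$ non-neighbors in $G'$. For $i=1,\dots,\ell+1$, let $v_i$ be a lightest vertex of $V_i$, let $w_i$ be its weight, and put $V_{i+1}=V_i\cap N_{G'}(v_i)$. This is possible since $|V_i|\ge(1-(i-1)\alpha-o(1))n$ and $1-\ell\alpha=x>0$.

Let $w_0=0$ and $\omega=w_1+\dots+w_\ell$. The $w_i$ are nondecreasing, so the total weight is at least $\sum_{i=1}^{\ell+1}(w_i-w_{i-1})|V_i|$. This gives
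\[
\alpha\omega+xw_{\ell+1}\le x+o(1).
\]
Map $v$ to $v_{\ell+1}$ and the $\ell$ color classes of $F-v$ to $v_1,\dots,v_\ell$. Averaging the cover inequality over the cyclic shifts of these classes gives
\[
\frac{f-1}{\ell}\,\omega+w_{\ell+1}\ge1.
\]
Since $\alpha-x(f-1)/\ell=(1-fx)/\ell>0$, we get $\omega=o(1)$ and $w_{\ell+1}=1-o(1)$. Thus $X:=V_{\ell+1}$ has $(x+o(1))n$ vertices, and the total weight outside $X$ is $o(n)$. So all but $o(n)$ vertices outside $X$ have weight less than $1/f$, and such vertices span no copy of $F$ in $G'$.
\end{proof}

By Claim~\ref{CLAIM:X}, \eqref{equ:nonedges} and stability, $V(G)\setminus X$ splits into sets $Y_1,\dots,Y_\ell$ of size $(\alpha+o(1))n$ such that all but $o(n^2)$ non-edges of $G$ lie inside these sets. After discarding $o(n)$ vertices from $X,Y_1,\dots,Y_\ell$, every vertex of $X$ has $o(n)$ non-neighbors, and every vertex of $Y_i$ has $o(n)$ non-neighbors outside $Y_i$.

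Fix a positive $\theta<\min\{x,\ c_F(1-x),\ (1-fx)/(f\ell)\}$. Let $t'=\lfloor\theta n\rfloor$, and choose $X'\subset X$ of size $t-t'$. The graph $G-X'$ has at least as many edges as a member of $K_{t'}\bowtie\EX(n-t,F)$, with equality only if all pairs meeting $X'$ are edges. Since $G\notin K_t\bowtie\EX(n-t,F)$, Theorem~\ref{THM:source} gives $t'+1$ disjoint copies of $F$ in $G-X'$.

Now extend each vertex of $X'$ in turn to a further disjoint copy of $F$, in which it plays the role of $v$. Place the color classes of $F-v$ in $Y_1,\dots,Y_\ell$, shifting them cyclically from one copy to the next. Altogether at most $f(t'+1)+(f-1)t/\ell+f$ vertices of each $Y_i$ are used, so $\Omega(n)$ always remain. Each vertex can therefore be chosen greedily. We obtain $t+1$ disjoint copies of $F$, a contradiction.

(iii) Part (ii) gives $\liminf s(n,F)/n\ge x_F$. There are $y>x_F$ arbitrarily close to $x_F$ with $\lambda_F(y)\ne1-(1-y)^2/\ell$. For each of them, Theorem~\ref{THM:general} gives $s(n,F)\le yn$ when $n$ is large.
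\end{proof}

\section{Concluding remarks}
Theorem~\ref{THM:clique} gives the extremal number but does not list all extremal graphs. These are not unique in general, as the results of~\cite{ABHP15,KPZ} show.

\begin{problem}
Describe $\EX(n,kK_r)$ for all $n$, $k$ and $r$.
\end{problem}

For general $F$ and $t$ beyond the range of Theorem~\ref{THM:range}, our result is only asymptotic. Our methods are also specific to graphs, and we do not extend the range of the hypergraph or rainbow theorems of~\cite{HLLYZ}. The following would be the hypergraph analogue of Theorem~\ref{THM:range}.

\begin{problem}
Let $F$ be a hypergraph satisfying the hypotheses of~\cite[Theorem~1.7]{HLLYZ}, and suppose that the formula for $\ex(n,(t+1)F)$ given there is asymptotically correct for all $t\le xn$. Is it exact for $t\le(x-\varepsilon)n$ and large $n$?
\end{problem}

\begin{thebibliography}{99}\small
\bibitem{AF} J.~Akiyama and P.~Frankl. On the size of graphs with complete-factors. \emph{J. Graph Theory}, 9:197--201, 1985.
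\bibitem{ABHP14} P.~Allen, J.~B\"ottcher, J.~Hladk\'y, and D.~Piguet. An extension of Tur\'an's theorem, uniqueness and stability. \emph{Electron. J. Combin.}, 21(4):P4.5, 2014.
\bibitem{ABHP15} P.~Allen, J.~B\"ottcher, J.~Hladk\'y, and D.~Piguet. A density Corr\'adi--Hajnal theorem. \emph{Canad. J. Math.}, 67:721--758, 2015.
\bibitem{BES} W.~G. Brown, P.~Erd\H{o}s, and M.~Simonovits. Extremal problems for directed graphs. \emph{J. Combin. Theory Ser. B}, 15:77--93, 1973.
\bibitem{CLSW} N.~Chen, X.~Liu, L.~Sun, and G.~Wang. Tiling $H$ in dense graphs. arXiv:2501.11450.
\bibitem{CLY} W.~Chen, C.~Lu, and L.-T. Yuan. Extremal graphs for two vertex-disjoint copies of a clique. \emph{Graphs Combin.}, 38, 2022.
\bibitem{CH} K.~Corr\'adi and A.~Hajnal. On the maximal number of independent circuits in a graph. \emph{Acta Math. Acad. Sci. Hungar.}, 14:423--439, 1963.
\bibitem{Er} P.~Erd\H{o}s. \"Uber ein Extremalproblem in der Graphentheorie. \emph{Arch. Math.}, 13:222--227, 1962.
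\bibitem{EG} P.~Erd\H{o}s and T.~Gallai. On maximal paths and circuits of graphs. \emph{Acta Math. Acad. Sci. Hungar.}, 10:337--356, 1959.
\bibitem{GH} C.~Grosu and J.~Hladk\'y. The extremal function for partial bipartite tilings. \emph{European J. Combin.}, 33:807--815, 2012.
\bibitem{HS} A.~Hajnal and E.~Szemer\'edi. Proof of a conjecture of P.~Erd\H{o}s. In \emph{Combinatorial Theory and its Applications II}, pages 601--623. North-Holland, 1970.
\bibitem{HHP} J.~Hladk\'y, P.~Hu, and D.~Piguet. Koml\'os's tiling theorem via graphon covers. arXiv:1607.08415.
\bibitem{HHLZ} J.~Hou, C.~Hu, X.~Liu, and Y.~Zhang. Density Hajnal--Szemer\'edi theorem for cliques of size four. arXiv:2501.00801.
\bibitem{HLLYZ} J.~Hou, H.~Li, X.~Liu, L.-T. Yuan, and Y.~Zhang. A step towards a general density Corr\'adi--Hajnal Theorem. arXiv:2302.09849.
\bibitem{KK} H.~A. Kierstead and A.~V. Kostochka. A short proof of the Hajnal--Szemer\'edi theorem on equitable colouring. \emph{Combin. Probab. Comput.}, 17:265--270, 2008.
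\bibitem{KS} J.~Koml\'os and M.~Simonovits. Szemer\'edi's regularity lemma and its applications in graph theory. In \emph{Combinatorics, Paul Erd\H{o}s is Eighty, Vol.~2}, pages 295--352. Bolyai Society, 1996.
\bibitem{KPXZ} A.~Kostochka, D.~Peng, Z.~Xiang, and L.~Zhang. Tur\'an number of three disjoint cliques of arbitrary sizes. arXiv:2610.38430.
\bibitem{KPZ} A.~Kostochka, D.~Peng, and L.~Zhang. Tur\'an number of four vertex-disjoint cliques. arXiv:2511.05401.
\bibitem{Mo} J.~W. Moon. On independent complete subgraphs in a graph. \emph{Canad. J. Math.}, 20:95--102, 1968.
\bibitem{MS} T.~S. Motzkin and E.~G. Straus. Maxima for graphs and a new proof of a theorem of Tur\'an. \emph{Canad. J. Math.}, 17:533--540, 1965.
\bibitem{Si} M.~Simonovits. A method for solving extremal problems in graph theory, stability problems. In \emph{Theory of Graphs (Tihany, 1966)}, pages 279--319. Academic Press, 1968.
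\bibitem{Zh} J.~Zhang. Extremal numbers for disjoint copies of a clique. \emph{Discrete Appl. Math.}, 347:263--270, 2024.
\bibitem{ZY} L.~Zhang and J.~Yin. The complete value of the Tur\'an number of $3K_{p+1}$. \emph{Discrete Math.}, 347:113941, 2024.
\end{thebibliography}
\end{document}
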